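\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\dive}{\operatorname{div}}

\title{An interaction Morawetz inequality and large data low regularity
scattering for the wave equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove an interaction Morawetz inequality for all defocusing wave equations on $\R^d$, $d\geq 4$. It shows that large solutions satisfy a Strichartz estimate of the free equation, with a constant that depends only on the dimension. We deduce that the energy critical equation scatters almost surely for the Wiener randomization of an arbitrary datum in $H^s\times H^{s-1}$, with $s>11/18$ in dimension $4$ and $s>8/9$ in dimension $5$. No symmetry and no spatial weight are assumed. We also obtain global regularity and scattering for a logarithmically supercritical equation with non radial data.
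\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to prove scattering for large and rough solutions of the defocusing wave equation when the data have no symmetry and are not concentrated around any particular point.

For the energy critical equation, the deterministic theory stops at $\dot H^1\times L^2$. In this space the solutions are global \cite{SS} and scatter \cite{BG,Na}. The proofs use identities centred at one point, like that of Morawetz \cite{Mo}. The published bounds on the scattering norm that we know of are at best of exponential type in the energy, see \cite{Tao1}.

To go below the critical regularity one chooses the data at random, following Nicolas Burq and Nikolay Tzvetkov \cite{BT}. Anne-Sophie de Suzzoni \cite{dS} obtained in this way large rough solutions on $\R^3$ that scatter, for powers between $3$ and $4$. Her data are radial and localized: they come from a Gibbs type measure on the sphere through the Penrose transform.

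A general element of $H^s\times H^{s-1}$ can instead be randomized on unit cubes in frequency. This is the Wiener randomization \cite{LM,BOP}. For the energy critical equation in dimensions $4$ and $5$, Oana Pocovnicu \cite{Po} showed that the resulting solutions are almost surely global. Benjamin Dodson, Jonas L\"uhrmann and Dana Mendelson \cite{DLM1,DLM2} proved scattering in dimension $4$ when the datum is radial before randomization. Bjoern Bringmann \cite{Br} removed the symmetry for $s>11/12$ by randomizing in physical space as well. Martin Spitz \cite{Sp} reached $s>5/6$ with a further randomization in the angle. To our knowledge, scattering for the Wiener randomization of an arbitrary datum was open in these dimensions for every $s<1$.

What is missing is an a priori estimate with no preferred centre. For the Schr\"odinger equation this is the interaction Morawetz inequality of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, extended to higher dimensions in \cite{TVZ}. The need for interaction identities adapted to waves is also pointed out in \cite{SZ}. If one copies the proof of \cite{CKSTT} with the energy density in place of the mass density, one meets a term containing $\partial_t^2(u^2)$, which has no sign.

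We will let two points interact when they lie on the same null hyperplane, rather than at the same time. In null coordinates the d'Alembertian is $2\partial_\tau\partial_a-\Delta_y$. The bad term becomes $\partial_\tau\partial_a(u^2)$, and it disappears when we integrate along the light rays parametrized by $a$. The conservation laws that remain resemble those of a Schr\"odinger equation in $d-1$ variables, and the computation of \cite{CKSTT} can be carried out on them. This Galilean structure of null hyperplanes is classical in physics \cite{Di,Su}.

\medskip

We now state the results. We consider real solutions of
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u+F'(u)=0,\qquad (t,x)\in\R\times\R^d,
\end{equation}
where $F\in C^1(\R)$ satisfies
\begin{equation}\label{defoc}
0\leq 2F(u)\leq uF'(u).
\end{equation}
This includes $F'(u)=m^2u+|u|^{p-1}u$ for all $m\geq0$ and $p>1$. We write $\Hs=\dot H^1\times L^2$, $\partial u=(\partial_tu,\nabla_xu)$ and
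$$E(u(t))=\int_{\R^d}\Big(\frac12|\partial u|^2+F(u)\Big)(t,x)\,dx .$$

\begin{theo}\label{th1}
Let $d\geq4$. Let $u$ be a solution of \eqref{nlw} on a compact interval $I$, of finite energy $E$, with $(u,\partial_tu)\in C(I,\Hs)$ and $F'(u)\in L^1(I,L^2)$. Then
$$\|u\|_{L^4(I,\dot B^{(5-d)/4}_{4,4})}\leq C_d\,E^{1/2},$$
where $C_d$ depends only on $d$. In particular, when $d=4$,
$$\|u\|_{L^4(I,L^{16/3})}\leq C\,E^{1/2}.$$
\end{theo}

For $F=0$ this is a Strichartz estimate, so the power of $E$ cannot be improved in this generality.

Next we describe the random data. Let $\psi\in C_c^\infty((-1,1)^d)$ be real and even, with $\sum_{k\in\Z^d}\psi(\xi-k)=1$. Let $g_{k,i}$, for $k\in\Z^d$ and $i\in\{0,1\}$, be standard Gaussian variables, real for $k=0$ and complex otherwise. They are independent except for the relations $g_{-k,i}=\overline{g_{k,i}}$. Given a real pair $(f_0,f_1)\in H^s\times H^{s-1}$, we set
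$$f_i^\omega=\sum_{k\in\Z^d}g_{k,i}(\omega)\,\psi(D-k)f_i ,$$
and we call $v^\omega$ the free wave with data $(f_0^\omega,f_1^\omega)$. The energy critical equation is
\begin{equation}\label{crit}
\partial_t^2u-\Delta u+|u|^{p-1}u=0,\qquad p=\frac{d+2}{d-2}.
\end{equation}

\begin{theo}\label{th2}
Let $d=4$ and $\frac{11}{18}<s<1$, or $d=5$ and $\frac89<s<1$. Let $(f_0,f_1)\in H^s\times H^{s-1}(\R^d)$. For almost every $\omega$, the following holds for all $(u_0,u_1)\in\Hs$:
\begin{itemize}
\item equation \eqref{crit} with data $(f_0^\omega+u_0,f_1^\omega+u_1)$ has a unique global solution $u=v^\omega+w$ such that $(w,\partial_tw)\in C(\R,\Hs)$ and $w\in L^p_{\rm loc}(\R,L^{2p})$,
\item this solution belongs to $L^p(\R,L^{2p})$,
\item there are free waves $w_\pm$ of finite energy such that
$$\lim_{t\to\pm\infty}\|\partial(u-v^\omega-w_\pm)(t)\|_{L^2}=0 .$$
\end{itemize}
\end{theo}

The proof does not use the deterministic large data theory. It recovers that theory in these two dimensions, with polynomial bounds. For instance, in dimension $4$, a solution of energy $E\geq1$ satisfies $\|u\|_{L^3(\R,L^6)}\leq CE^{5/6}$.

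Theorem \ref{th1} also lets us go slightly beyond the critical power. In dimension $3$, Terence Tao \cite{Tao2} did so by a logarithm for radial data, and Tristan Roy \cite{Roy} by a small power of a double logarithm for general data.

\begin{theo}\label{th3}
Let $d=4$ and $F'(u)=u^3\log^\gamma(2+u^2)$ with $0\leq\gamma\leq\frac12$. For all smooth compactly supported data, the solution of \eqref{nlw} is global, smooth and bounded, and it scatters in $\Hs$.
\end{theo}

The proof of Theorem \ref{th1} uses the positivity of $-\Delta^2|y|$ in $\R^{d-1}$. This fails when $d=3$, so the dimension considered in \cite{dS} is not covered. We do not claim that the exponents $\frac{11}{18}$, $\frac89$ and $\frac12$ are optimal.

\paragraph{Plan of the paper}

Part two gathers the Strichartz inequalities, the null coordinates and a bound on Gaussian series.

Part three contains the interaction inequality, for an equation with a source term, and the proof of Theorem \ref{th1}.

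Part four gives the almost sure bounds on $v^\omega$.

Part five proves Theorem \ref{th2}. As in the high-low method of Bourgain \cite{Bo}, used with random data in \cite{LM}, the low frequencies of $v^\omega$ are counted in the energy. The interaction inequality then controls the work done by the high frequencies over all times.

Part six proves Theorem \ref{th3}.

\section{Preliminaries}

\subsection{Besov spaces and Strichartz inequalities}

We write $\Box=\partial_t^2-\Delta$. The notation $A\lesssim B$ means $A\leq CB$. In parts two and three, $C$ depends only on $d$ and on the fixed cut-off functions.

Let $P_N=\chi(D/N)$, $N\in2^{\Z}$, be a Littlewood--Paley decomposition of $\R^d$, with $\chi$ supported in $\frac12\leq|\xi|\leq2$. The norm of $f$ in $\dot B^\sigma_{4,m}$ is the $\ell^m$ norm of the sequence $N^\sigma\|P_Nf\|_{L^4}$. We recall the Sobolev embedding
\begin{equation}\label{sob}
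\dot B^\sigma_{4,m}\subset L^r\qquad\text{if }\ \sigma>0,\quad\frac1r=\frac14-\frac\sigma d>0,\quad m\leq r .
\end{equation}

\begin{definition}
For an interval $I$ we set $B(I)=L^4(I,\dot B^{(5-d)/4}_{4,4})$. In dimensions $4$ and $5$ we also set $S(I)=L^p(I,L^{2p})$, with $p$ as in \eqref{crit}, and
$$W(I)=L^2(I,L^8)\ \text{ if } d=4,\qquad W(I)=L^2(I,\dot B^{1/4}_{4,2})\ \text{ if }d=5 .$$
\end{definition}

\begin{proposition}[Strichartz inequalities, \cite{KeT}]
Let $t_0\in I$. For $d\in\{4,5\}$,
\begin{equation}\label{str1}
\|w\|_{S(I)}+\|w\|_{W(I)}+\|\partial w\|_{L^\infty(I,L^2)}\lesssim\|\partial w(t_0)\|_{L^2}+\|\Box w\|_{L^1(I,L^2)} .
\end{equation}
For $d=4$,
\begin{equation}\label{str2}
\|w\|_{L^4(I,L^{16/5})}+\|\partial w\|_{L^\infty(I,\dot H^{-1/2})}\lesssim\|\partial w(t_0)\|_{\dot H^{-1/2}}+\|\Box w\|_{L^{4/3}(I,L^{16/11})} .
\end{equation}
\end{proposition}

\begin{proposition}[Strichartz inequality on unit cubes, \cite{KlT}]
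Let $d\geq4$, $2<q<\infty$ and $\frac2q+\frac{d-1}r=\frac{d-1}2$. For $|k|\geq2\sqrt d$,
\begin{equation}\label{cube}
\|e^{\pm it|D|}\psi(D-k)f\|_{L^q(\R,L^r)}\leq C_q\,|k|^{1/q}\,\|\psi(D-k)f\|_{L^2} .
\end{equation}
\end{proposition}

\begin{lemma}\label{interp}
On any interval,
$$\|w\|_S^3\lesssim\|w\|_B^2\,\|w\|_W\ \text{ if }d=4,\qquad
\|w\|_S^{7/3}\lesssim\|w\|_B^{2/3}\,\|w\|_W^{5/3}\ \text{ if }d=5 .$$
\end{lemma}

\begin{proof}
If $d=4$, then $\dot B^{1/4}_{4,4}\subset L^{16/3}$ by \eqref{sob}, and $\|f\|_{L^6}\leq\|f\|_{L^{16/3}}^{2/3}\|f\|_{L^8}^{1/3}$. If $d=5$, then \eqref{sob} and H\"older's inequality for sequences give
$$\|f\|_{L^{14/3}}\lesssim\|f\|_{\dot B^{5/28}_{4,7/3}}\leq\|f\|_{\dot B^0_{4,4}}^{2/7}\,\|f\|_{\dot B^{1/4}_{4,2}}^{5/7}.$$
In both cases we conclude by H\"older's inequality in time.
\end{proof}

\subsection{Null coordinates}

Let $n=d-1\geq3$. We write $x=(x_1,y)$ with $y\in\R^n$, and
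$$\tau=\frac{t+x_1}{\sqrt2},\qquad a=\frac{t-x_1}{\sqrt2}.$$
Then $dt\,dx=d\tau\,dy\,da$ and $\Box=2\partial_\tau\partial_a-\Delta_y$. We abbreviate $\partial_aw$ to $w_a$.

Replacing $x_1$ by any of the coordinates $\pm x_i$ gives $2d$ such systems, which we call the \emph{frames}. A statement proved in one frame holds in all of them. Note that
\begin{equation}\label{frames}
|\partial w|\lesssim\sum_{\rm frames}|w_a| .
\end{equation}

\begin{definition}
Fix $T>0$. A \emph{finite energy wave} is a real solution on $\R\times\R^d$ of $\Box w=h$, with data in $\Hs$ at $t=0$ and with $h\in L^1(\R,L^2)$ supported in $0\leq t\leq T$. It is a \emph{test wave} if its data are in $C_c^\infty(\R^d)$ and $h\in C_c^\infty((0,T)\times\R^d)$. Its \emph{flux} is
$$\Phi(w)=\operatorname*{ess\,sup}_{\tau}\int\big(w_a^2+|\nabla_yw|^2\big)(\tau,y,a)\,dy\,da .$$
\end{definition}

\begin{lemma}\label{flux}
Every finite energy wave satisfies
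\begin{equation}\label{fluxeq}
\Phi(w)\lesssim\sup_{\tau_0}\Big(\frac12\|\partial w(0)\|_{L^2}^2+\int_{\tau<\tau_0}h\,\partial_tw\,dt\,dx\Big).
\end{equation}
Moreover, there are test waves $w^\nu$ such that $\partial w^\nu\to\partial w$ in $L^\infty_tL^2_x$, $\Box w^\nu\to h$ in $L^1_tL^2_x$, and $\Phi(w^\nu-w)\to0$.
\end{lemma}

\begin{proof}
Let $w$ be a test wave and let $R>T$. We integrate
$$h\,\partial_tw=\tfrac12\partial_t|\partial w|^2-\dive_x(\partial_tw\,\nabla_xw)$$
over $\{\tau<\tau_0,\ |t|<R\}$. The face $t=R$ gives a non negative term. The face $t=-R$ gives at most $\frac12\|\partial w(0)\|_{L^2}^2$ in absolute value. The null face gives the integral of $2^{-1/2}(w_a^2+\frac12|\nabla_yw|^2)\,dy\,da$. Letting $R\to\infty$ proves \eqref{fluxeq} for test waves.

In general, we approximate the data and the source of $w$ by test functions. The energy inequality gives $\partial w^\nu\to\partial w$ in $L^\infty_tL^2_x$. Applied to differences, \eqref{fluxeq} shows that $(w^\nu_a,\nabla_yw^\nu)$ is a Cauchy sequence in $L^\infty_\tau L^2_{y,a}$. Hence $\Phi(w^\nu-w)\to0$, and \eqref{fluxeq} passes to the limit.
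\end{proof}

Since $n\geq3$, Hardy's inequality holds in the variable $y$. For every $t$, almost every $x_1$ and every $y'\in\R^n$,
\begin{equation}\label{hardy}
\big\|\,|y-y'|^{-1}w(t,x_1,y)\big\|_{L^2_y}\leq2\,\|\nabla_yw(t,x_1,y)\|_{L^2_y}.
\end{equation}

\subsection{Gaussian series}

We need only the following standard bound, see \cite{BT}.

\begin{lemma}\label{gauss}
For $2\leq m<\infty$ and all complex numbers $c_{k,i}$,
$$\Big\|\sum_{k,i}g_{k,i}c_{k,i}\Big\|_{L^m_\omega}\leq C\sqrt m\,\Big(\sum_{k,i}|c_{k,i}|^2\Big)^{1/2}.$$
\end{lemma}

\section{A space-time bound valid for every defocusing non linearity}

\subsection{Conservation laws on a family of light rays}

\begin{definition}
With a finite energy wave $w$ we associate the following functions of $(\tau,y)$:
$$\rho=\int w_a^2\,da,\quad j=-\int w_a\nabla_yw\,da,\quad
\Sigma_{il}=\int\partial_{y_i}w\,\partial_{y_l}w\,da,\quad \mu=\int w^2\,da .$$
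\end{definition}

The norms of $\rho$ and $j$ in $L^\infty_\tau L^1_y$ are at most $\Phi(w)$. By \eqref{hardy}, $\mu$ is finite almost everywhere.

Let $w$ be a test wave. Then $w$ and all its derivatives are $O(\langle t\rangle^{-n/2})$, and they are supported in a set $|x|\leq|t|+R$. When $\tau$ stays bounded, we have $\langle t\rangle\sim\langle a\rangle$, and on this set
$$|y|^2\leq2\tau a+2R|t|+R^2=O(\langle a\rangle).$$
Hence $\rho$, $j$, $\Sigma$, $\mu$ and their derivatives are $O(\langle y\rangle^{2-2n})$, locally uniformly in $\tau$. As $n\geq3$, they are integrable in $y$. This justifies the integrations by parts below.

In this subsection and the next, $\nabla$, $\Delta$, $\dive$ and $\partial_i$ act on $y$, and repeated indices are summed.

\begin{lemma}\label{laws}
For a test wave,
\begin{align*}
\partial_\tau\rho&=-\dive j+\int hw_a\,da,\\
\partial_\tau j_i&=-\partial_l\Sigma_{il}+\frac14\partial_i\Delta\mu-\int h\,\partial_iw\,da+\frac12\partial_i\int hw\,da .
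\end{align*}
\end{lemma}

\begin{proof}
The equation reads $2\partial_\tau w_a=\Delta w+h$. Therefore
$$\partial_\tau(w_a^2)=\dive(w_a\nabla w)-\tfrac12\partial_a|\nabla w|^2+hw_a ,$$
and we get the first law by integrating in $a$.

For the second law, we integrate by parts in $a$:
\begin{align*}
\partial_\tau j_i&=-\int\big(\partial_\tau w_a\,\partial_iw-w\,\partial_i\partial_\tau w_a\big)\,da\\
&=-\int(\Delta w+h)\,\partial_iw\,da+\frac12\partial_i\int w\,(\Delta w+h)\,da .
\end{align*}
We then use
$$\Delta w\,\partial_iw=\partial_l(\partial_lw\,\partial_iw)-\tfrac12\partial_i|\nabla w|^2,\qquad
w\Delta w=\tfrac12\Delta(w^2)-|\nabla w|^2 .$$
The two terms containing $|\nabla w|^2$ cancel.
\end{proof}

\subsection{The interaction functional}

\begin{definition}
With convolutions taken in $y$, we set
$$X=\frac y{|y|}*\rho,\qquad Y=\frac{y_i}{|y|}*j_i,\qquad V=\frac1{|y|}*\rho,$$
$$\Lambda w=X\cdot\nabla w+\frac{n-1}2\,Vw+Yw_a .$$
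We also set
$$\I(w)=\int\rho\,\mu\,dy\,d\tau\ \text{ if }d=4,\qquad
\I(w)=\int\frac{\rho(\tau,y')\,\mu(\tau,y)}{|y-y'|^3}\,dy\,dy'\,d\tau\ \text{ if }d\geq5 .$$
\end{definition}

The functions $X$, $Y$ and $V$ do not depend on $a$. We have $\dive X=(n-1)V$ and $|X|,|Y|\leq\Phi(w)$. Fixing $t$ and $x_1$ fixes $\tau$, so Minkowski's inequality and \eqref{hardy} give
\begin{equation}\label{Vw}
\|Vw(t)\|_{L^2_x}\leq2\,\|\rho\|_{L^\infty_\tau L^1_y}\,\|\partial w(t)\|_{L^2_x}.
\end{equation}

\begin{proposition}\label{linear}
There is $c_d>0$ such that every finite energy wave satisfies
$$c_d\,\I(w)\leq2\,\Phi(w)^2+\int h\,\Lambda w\,dt\,dx .$$
\end{proposition}

\begin{proof}
Let first $w$ be a test wave. Set $\phi(y)=|y|$ and
$$\mathcal M(\tau)=\iint\rho(\tau,y')\,\nabla\phi(y-y')\cdot j(\tau,y)\,dy\,dy' .$$
Then $|\mathcal M|\leq\Phi(w)^2$. By Lemma \ref{laws} and integration by parts,
\begin{align*}
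\mathcal M'(\tau)={}&\iint\partial_i\partial_l\phi(y-y')\,\big[\rho(y')\Sigma_{il}(y)-j_i(y)j_l(y')\big]\,dy\,dy'\\
&-\frac14\int(\Delta^2\phi*\rho)\,\mu\,dy-\int h\,\Lambda w\,dy\,da .
\end{align*}
The sign of the term $Yw_a$ comes from the oddness of $\nabla\phi$.

We symmetrize the first integral in $y$ and $y'$. It becomes
$$\frac12\int\partial_i\partial_l\phi(y-y')\,\zeta_i\,\zeta_l\,dy\,dy'\,da\,da',$$
where
$$\zeta=w_a(y',a')\,\nabla w(y,a)-w_a(y,a)\,\nabla w(y',a').$$
It is non negative because $\phi$ is convex.

For the second integral, $-\Delta^2\phi$ equals $8\pi\delta_0$ if $n=3$, and $(n-1)(n-3)|y|^{-3}$ if $n\geq4$. Integrating in $\tau$ over larger and larger intervals proves the proposition for test waves.

For a general $w$, take the approximations $w^\nu$ of Lemma \ref{flux}. Then $\rho^\nu\to\rho$ and $j^\nu\to j$ in $L^\infty_\tau L^1_y$, so $X^\nu\to X$ and $Y^\nu\to Y$ in $L^\infty$. The bound \eqref{Vw} is bilinear in $\rho$ and $w$, so $V^\nu w^\nu\to Vw$ in $L^\infty_tL^2_x$. Hence the right hand side converges. Along a subsequence, $w^\nu\to w$ and $\rho^\nu\to\rho$ almost everywhere, and Fatou's lemma gives $\I(w)\leq\liminf\I(w^\nu)$.
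\end{proof}

\subsection{The non linear term}

\begin{proposition}\label{morawetz}
Let $F$ satisfy \eqref{defoc}. Let $(w,\partial_tw)\in C([0,T],\Hs)$ solve
$$\Box w+F'(w)=e,$$
with $e$ and $F'(w)$ in $L^1([0,T],L^2)$ and $E(w(0))<\infty$. Extend $w$ as a free wave outside $[0,T]$, and set
$$\E=E(w(0))+\int_0^T\!\!\int|e|\,|\partial w|\,dx\,dt .$$
Then $E(w(t))\leq\E$ on $[0,T]$. In every frame, $\Phi(w)\lesssim\E$ and
\begin{equation}\label{main}
\I(w)+\int_0^T\!\!\int V\,\big(wF'(w)-2F(w)\big)\,dx\,dt\lesssim\E^2+\int_0^T\!\!\int V\,|e|\,|w|\,dx\,dt .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{defoc}, $F(w)$ is locally integrable. By the chain rule, its derivatives are $F'(w)\partial w\in L^1([0,T]\times\R^d)$. Hence $t\mapsto F(w(t))$ is absolutely continuous with values in $L^1$, and
$$E(w(t))=E(w(0))+\int_0^t\!\!\int e\,\partial_tw\leq\E .$$

The extended function is a finite energy wave with $h=1_{[0,T]}(t)\,(e-F'(w))$. For fixed $x$, the conditions $0<t<T$ and $\tau<\tau_0$ define an interval in $t$ that is empty or starts at $0$. As $F\geq0$,
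$$-\int_{0<t<T,\ \tau<\tau_0}\partial_tF(w)\,dt\,dx\leq\int F(w(0))\,dx .$$
Thus \eqref{fluxeq} gives $\Phi(w)\lesssim\E$.

We now compute $\int h\,\Lambda w$. All the integrals below converge absolutely, by \eqref{Vw} and \eqref{defoc}.

For $g\in W^{1,1}(\R^n)$, polar coordinates centred at $y'$ give
$$\int\nabla_yg\cdot\frac{y-y'}{|y-y'|}\,dy=-(n-1)\int\frac{g}{|y-y'|}\,dy .$$
We apply this to $g=F(w(t,x_1,\cdot))$ and integrate against $\rho(\tau,y')$. We get
$$-\int_0^T\!\!\int F'(w)\Big(X\cdot\nabla_yw+\frac{n-1}2Vw\Big)=-\frac{n-1}2\int_0^T\!\!\int V\,\big(wF'(w)-2F(w)\big).$$
Since $Y$ does not depend on $a$, the term containing it reduces to boundary terms:
$$\Big|\int_0^T\!\!\int Y\,\partial_aF(w)\Big|=\frac1{\sqrt2}\,\Big|\Big[\int Y\,F(w)\,dx\Big]_{t=0}^{t=T}\Big|\lesssim\E^2 .$$
Finally,
$$\Big|\int_0^T\!\!\int e\,\Lambda w\Big|\lesssim\Phi(w)\,\E+\int_0^T\!\!\int V|e||w| .$$
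Inserting these three facts in Proposition \ref{linear} gives \eqref{main}.
\end{proof}

\subsection{Back to the variables $t$ and $x$}

\begin{proposition}\label{besov}
Every finite energy wave satisfies
$$\|w\|_{B(\R)}^4=\sum_NN^{5-d}\,\|P_Nw\|_{L^4_{t,x}}^4\lesssim\sum_{\rm frames}\I(w).$$
\end{proposition}

\begin{proof}
On the support of $\chi$, the function $\sum_l|e^{i\xi_l}-1|^2$ does not vanish. So $\chi(\xi)=\sum_l\chi_l(\xi)(e^{i\xi_l}-1)$ with $\chi_l\in C_c^\infty$. If $(\mathbf e_l)$ is the canonical basis, this means
$$P_Nw=\sum_{l=1}^d\chi_l(D/N)\big[w(t,x+\mathbf e_l/N)-w(t,x)\big].$$
The space-time vector $(0,\mathbf e_l/N)$ is the difference of the two null vectors $(1,\pm\mathbf e_l)/(2N)$. Hence each bracket is, up to translations and signs, a sum of two functions of the form
$$\delta_Nw=w\Big(\tau,y,a+\frac1{\sqrt2N}\Big)-w(\tau,y,a),$$
taken in two different frames.

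The kernel of $\chi_l(D/N)$ is bounded by $CN\langle Nx_1\rangle^{-2}k_N(y)$, where $k_N(y)=N^n\langle Ny\rangle^{-n-1}$. By Young's inequality in $x_1$, it is enough to prove in one frame that
\begin{equation}\label{goal}
\sum_NN^{5-d}\,\big\|k_N*_y|\delta_Nw|\big\|_{L^4}^4\lesssim\I(w).
\end{equation}

Let $b=\sqrt{\rho\mu}$. On almost every ray,
\begin{equation}\label{ray}
\sup_aw^2\leq b,\qquad
\sum_NN\|\delta_Nw\|_{L^2_a}^2\lesssim\sum_N\min\Big(N\mu,\frac\rho N\Big)\lesssim b .
\end{equation}
By the Cauchy--Schwarz inequality, $(k_N*|\delta_Nw|)^2\lesssim k_N*|\delta_Nw|^2\lesssim k_N*b$. Therefore
$$\big\|k_N*|\delta_Nw|\big\|_{L^4}^4\lesssim\int(k_N*k_N*b)\,\|\delta_Nw\|_{L^2_a}^2\,dy\,d\tau .$$
Since $k_N*k_N\lesssim k_N$, the left hand side of \eqref{goal} is at most
$$C\int b\ \sup_N\big(N^{4-d}k_N*b\big)\,dy\,d\tau .$$

If $d=4$, the supremum is controlled by the Hardy--Littlewood maximal function of $b$ in $y$. The integral is then at most $C\int b^2=C\,\I(w)$.

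If $d\geq5$, we use $N^{4-d}k_N(y)\leq|y|^{-3}$ and
$$2\,b(y)\,b(y')\leq\rho(y)\mu(y')+\rho(y')\mu(y).$$
This proves \eqref{goal} in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume that $I=[0,T]$. Proposition \ref{morawetz} with $e=0$ gives $\I(u)\lesssim E^2$ in every frame. We conclude by Proposition \ref{besov} and, for $d=4$, by \eqref{sob}.
\end{proof}

\begin{remark}
No growth condition on $F$ was used. Theorem \ref{th1} thus applies, up to their blow-up time, to the smooth solutions of defocusing supercritical equations constructed in \cite{CIP}. There is no contradiction, since the bound has the scaling of the energy.
\end{remark}

\section{Typical properties of the free evolution}

In this part and the next, $d\in\{4,5\}$.

\begin{definition}
In dimension $4$, with $Q$ running over the unit cubes of the integer grid of $\R\times\R^4$, we set
$$\|z\|_Z=\Big(\sum_Q\|z\|_{L^\infty(Q)}^{10/3}\Big)^{3/10}.$$
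\end{definition}

We have $v^\omega=\sum_{k,i}g_{k,i}v_{k,i}$, where
$$v_{k,0}=\cos(t|D|)\,\psi(D-k)f_0,\qquad v_{k,1}=\frac{\sin(t|D|)}{|D|}\,\psi(D-k)f_1 .$$
For dyadic $M\geq8$, let $v_M$ be the part of this sum where $M<|k|\leq2M$. The part where $|k|\leq8$ is a free wave of finite energy.

\begin{proposition}\label{random}
Let $\sigma<s$. Almost surely there is $K<\infty$ such that, for all dyadic $M\geq8$,
$$\|\partial v_M(0)\|_{L^2}\leq KM^{1-\sigma},\qquad\|v_M(0)\|_{L^{p+1}}\leq KM^{-\sigma},\qquad\|v_M\|_{S(\R)}\leq KM^{1/p-\sigma},$$
and, if $d=4$, $\|v_M\|_Z\leq KM^{3/10-\sigma}$.
\end{proposition}

\begin{proof}
It is enough to prove the same bounds for the expectations, with some $\sigma'>\sigma$ in place of $\sigma$. Indeed, if we then divide each norm by the stated power of $M$ and sum over $M$, we get an integrable random variable.

Let $c_k=\|\psi(D-k)f_0\|_{L^2}+|k|^{-1}\|\psi(D-k)f_1\|_{L^2}$. Sums below are over $M<|k|\leq2M$, and constants may depend on $(f_0,f_1)$. We have $\sum c_k^2\lesssim M^{-2s}$.

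Let $\|\cdot\|$ be a Lebesgue or mixed Lebesgue norm with exponents in $[2,\infty)$. Lemma \ref{gauss} and Minkowski's inequality give
\begin{equation}\label{square}
\mathbb E\Big\|\sum g_{k,i}\varphi_{k,i}\Big\|\lesssim\Big(\sum\|\varphi_{k,i}\|^2\Big)^{1/2}
\end{equation}
for all functions $\varphi_{k,i}$. By Bernstein's inequality on a unit cube, $\|\partial v_{k,i}(0)\|_{L^2}\lesssim Mc_k$ and $\|v_{k,i}(0)\|_{L^{p+1}}\lesssim c_k$.

We apply \eqref{cube} with $(q,r)=(3,\frac{18}5)$ if $d=4$, and $(q,r)=(\frac73,\frac72)$ if $d=5$. In both cases $q=p$ and $r\leq2p$. Bernstein's inequality then gives $\|v_{k,i}\|_S\lesssim M^{1/p}c_k$. The first three bounds follow from \eqref{square}.

Let now $d=4$. The space-time spectrum of $v_{k,i}$ lies in two balls of bounded radius. So $v_{k,i}$ is reproduced by convolution with a kernel that decays rapidly, uniformly in $k$. Its norm in $Z$ is therefore controlled by its norm in $L^{10/3}_{t,x}$, and the same holds for $\partial v_{k,i}$. By \eqref{cube} with $q=r=\frac{10}3$,
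\begin{equation}\label{Zk}
\|v_{k,i}\|_Z+M^{-1}\|\partial v_{k,i}\|_Z\lesssim M^{3/10}c_k .
\end{equation}
Let $m>5$. Sobolev's inequality on the subcubes of $Q$ of side $1/M$ gives
$$\|v_M\|_{L^\infty(Q)}\leq C_mM^{5/m}\big(\|v_M\|_{L^m(Q)}+M^{-1}\|\partial v_M\|_{L^m(Q)}\big).$$
By Lemma \ref{gauss}, the $L^m_\omega$ norm of the right hand side, and hence its $L^{10/3}_\omega$ norm, is at most
$$C_mM^{5/m}\Big(\sum_{k,i}\|v_{k,i}\|_{L^\infty(Q)}^2+M^{-2}\|\partial v_{k,i}\|_{L^\infty(Q)}^2\Big)^{1/2}.$$
We take the $\ell^{10/3}$ norm in $Q$, and use Minkowski's inequality and \eqref{Zk}. This gives $\mathbb E\|v_M\|_Z\leq C_mM^{5/m+3/10-s}$. It remains to choose $m$ large.
\end{proof}

\section{Scattering}

\subsection{The perturbed equation}

Here $F(u)=|u|^{p+1}/(p+1)$. Given a real function $z\in S(\R)$, we consider
\begin{equation}\label{pert}
\Box w+F'(w+z)=0,\qquad(w,\partial_tw)(0)\in\Hs .
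\end{equation}
We only discuss positive times, the negative ones being symmetric. The local theory is standard, see \cite{Po}.

\begin{lemma}\label{local}
Problem \eqref{pert} has a unique maximal solution with $(w,\partial_tw)\in C([0,T^*),\Hs)$ and $w\in S([0,T])$ for all $T<T^*$. If $w\in S([0,T^*))$, then $T^*=\infty$ and $w$ scatters in $\Hs$.
\end{lemma}

\begin{proof}
H\"older's inequality gives
$$\|F'(w+z)-F'(\tilde w+z)\|_{L^1L^2}\lesssim\big(\|w\|_S+\|\tilde w\|_S+\|z\|_S\big)^{p-1}\|w-\tilde w\|_S .$$
By \eqref{str1}, Duhamel's formula is a contraction on any interval where $z$ and the free evolution of the data are small in $S$. The same estimate gives uniqueness.

If $w\in S([0,T^*))$, then $\Box w\in L^1([0,T^*),L^2)$. So $(w,\partial_tw)(t)$, brought back to time $0$ by the free flow, converges in $\Hs$ as $t\to T^*$. If $T^*$ were finite we could continue the solution. Hence $T^*=\infty$, and this convergence is scattering.
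\end{proof}

For $T<T^*$, Proposition \ref{morawetz} applies to $w$ on $[0,T]$, with
\begin{equation}\label{err}
e=F'(w)-F'(w+z),\qquad|e|\lesssim|z|\,|w|^{p-1}+|z|^p .
\end{equation}
We write $\E(T)$ for the corresponding quantity $\E$. It is continuous in $T$, and $\E(0)=E(w(0))$.

\subsection{Dimension four}

\begin{proposition}\label{four}
Let $d=4$. There is $c\in(0,1)$ with the following property. Suppose that $E_0\geq1$ and
$$E(w(0))\leq E_0,\qquad\|z\|_Z\leq c\,E_0^{-2/5},\qquad\|z\|_{S(\R)}^3\leq c\,E_0^{1/2}.$$
Then $T^*=\infty$ and $\|w\|_{S([0,\infty))}\lesssim E_0^{5/6}$.
\end{proposition}

\begin{proof}
Let $T<T^*$ be such that $\E(T)\leq2E_0$. We will show that $\E(T)\leq\frac32E_0$. Space-time integrals are taken over $0<t<T$, while $\rho$ and $\mu$ are those of the extended wave.

\smallskip

\emph{First step: the interaction bound.} Fix a frame. We have $wF'(w)-2F(w)=w^4/2$, and $|e||w|\leq\varepsilon w^4+C_\varepsilon z^4$ for every $\varepsilon>0$. The integral $\int Vw^4$ is finite by \eqref{Vw}, so for small $\varepsilon$ the term $\varepsilon\int Vw^4$ can be absorbed in \eqref{main}.

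For every unit cube $Q$ we have $\int_QV\lesssim\Phi(w)\lesssim E_0$. Hence $\int Vz^4\lesssim E_0\|z\|_Z^4\leq E_0$. We obtain
\begin{equation}\label{both}
\int\rho\,\mu\,dy\,d\tau+\int Vw^4\,dt\,dx\lesssim E_0^2 .
\end{equation}

\emph{Second step: the work done by $z$.} Let $\theta=J\times\theta'$ run over the unit cubes of the integer grid of $\R_\tau\times\R^3_y$. Set
$$m_\theta=\int_{\theta\times\R_a}1_{0<t<T}\;w^2|w_a|\,d\tau\,dy\,da,\qquad z_\theta=\|z\|_{L^\infty(\theta\times\R_a)}.$$
We bound $m_\theta$ in two ways.

By \eqref{ray}, $\int w^2|w_a|\,da\leq\sup_a|w|\,\sqrt{\rho\mu}\leq(\rho\mu)^{3/4}$. H\"older's inequality on $\theta$ gives
$$m_\theta^{4/3}\leq\int_\theta\rho\,\mu\,dy\,d\tau .$$
Next, $\int_{\theta'}\rho(\tau,y')\,dy'\leq\sqrt3\,V(\tau,y)$ for all $y\in\theta'$. The Cauchy--Schwarz inequality, first in $(y,a)$ and then in $\tau$, gives
$$m_\theta^2\leq\int_J\Big(\int_{\theta'}\rho\Big)\Big(\int_{\theta'\times\R_a}1_{0<t<T}\,w^4\Big)d\tau\leq\sqrt3\int_{\theta\times\R_a}1_{0<t<T}\,Vw^4 .$$
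Since $\frac43<\frac{10}7<2$, these two bounds and \eqref{both} give $\sum_\theta m_\theta^{10/7}\lesssim E_0^2$.

Each cube $Q$ meets a bounded number of the columns $\theta\times\R_a$. So $\sum_\theta z_\theta^{10/3}\lesssim\|z\|_Z^{10/3}$, and by H\"older's inequality
$$\int|z|\,w^2\,|w_a|\leq\sum_\theta z_\theta m_\theta\lesssim\|z\|_Z\,E_0^{7/5}\leq c\,E_0 .$$
We sum over the frames and use \eqref{frames}. We also have
$$\int|z|^3|\partial w|\leq\|z\|_S^3\,\|\partial w\|_{L^\infty L^2}\lesssim c\,E_0 .$$
By \eqref{err}, $\E(T)\leq E_0+Cc\,E_0\leq\frac32E_0$ if $c$ is small. By continuity, $\E(T)\leq2E_0$ and \eqref{both} hold for all $T<T^*$.

\smallskip

\emph{Third step: the scattering norm.} By \eqref{both} and Proposition \ref{besov}, $\|w\|_{B([0,T])}^4\lesssim E_0^2$. Let $\eta$ be a small absolute constant. We cut $[0,T]$ into $O(E_0^2)$ intervals $I$ on which $\|w\|_{B(I)}\leq\eta$. On each of them $\|w\|_{W(I)}$ is finite, and \eqref{str1} and Lemma \ref{interp} give
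$$\|w\|_{W(I)}\lesssim E_0^{1/2}+\|z\|_S^3+\eta^2\|w\|_{W(I)} .$$
Hence $\|w\|_{W(I)}\lesssim E_0^{1/2}$ and $\|w\|_{S(I)}^3\lesssim E_0^{1/2}$. Summing, $\|w\|_{S([0,T])}^3\lesssim E_0^{5/2}$ uniformly in $T$. We conclude by Lemma \ref{local}.
\end{proof}

\subsection{Dimension five}

\begin{proposition}\label{five}
Let $d=5$. There is $c\in(0,1)$ with the following property. Suppose that $E_0\geq1$ and
$$E(w(0))\leq E_0,\qquad\|z\|_{S(\R)}\leq c\,E_0^{-29/14}.$$
Then $T^*=\infty$ and $\|w\|_{S([0,\infty))}\lesssim E_0^{27/14}$.
\end{proposition}

\begin{proof}
Let $T<T^*$ be such that $\|e\|_{L^1([0,T],L^2)}\leq E_0^{1/2}$. Then $\E\leq E_0+(2E_0\E)^{1/2}$, so $\E\lesssim E_0$. By \eqref{Vw}, $\int V|e||w|\lesssim E_0^2$. Propositions \ref{morawetz} and \ref{besov} give $\|w\|_{B([0,T])}^4\lesssim E_0^2$.

Let $\eta$ be a small absolute constant. We cut $[0,T]$ into $O(E_0^4)$ intervals $I$ on which $\|w\|_{B(I)}\leq\eta E_0^{-1/2}$. By \eqref{str1} and Lemma \ref{interp},
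$$\|w\|_{W(I)}\lesssim E_0^{1/2}+\eta^{2/3}E_0^{-1/3}\,\|w\|_{W(I)}^{5/3},$$
and the same holds on every subinterval of $I$. By continuity in the right endpoint, $\|w\|_{W(I)}\lesssim E_0^{1/2}$. Hence $\|w\|_{S(I)}^{7/3}\lesssim E_0^{1/2}$, and summing gives $\|w\|_{S([0,T])}^{7/3}\lesssim E_0^{9/2}$.

Now \eqref{err} yields
$$\|e\|_{L^1([0,T],L^2)}\lesssim\|z\|_S\big(\|w\|_S+\|z\|_S\big)^{4/3}\lesssim c\,E_0^{-29/14}E_0^{18/7}=c\,E_0^{1/2}.$$
For small $c$ this improves the assumption on $e$ by a factor $2$. By continuity, the assumption holds for all $T<T^*$, and so does the bound on $\|w\|_S$. We conclude by Lemma \ref{local}.
\end{proof}

Taking $z=0$ in Propositions \ref{four} and \ref{five} gives the polynomial bounds announced in the introduction.

\subsection{Almost sure scattering}

\begin{proof}[Proof of Theorem \ref{th2}]
Choose $\sigma<s$ with $\sigma>\frac{11}{18}$ if $d=4$, and $\sigma>\frac89$ if $d=5$. Fix $\omega$ for which the bounds of Proposition \ref{random} hold. This choice does not depend on $(u_0,u_1)$.

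For dyadic $N\geq8$, set $z=\sum_{M\geq N}v_M$. Then $v^\omega-z$ is a free wave of finite energy, so it belongs to $S(\R)$. Hence $u$ is a solution in the class of the theorem if and only if $\tilde w=u-z$ solves \eqref{pert} in the class of Lemma \ref{local}. The data of $\tilde w$ are $(u_0,u_1)$ plus those of $v^\omega-z$.

We sum the bounds of Proposition \ref{random}. The norm $\|\tilde w(0)\|_{L^{p+1}}$ is bounded independently of $N$. We get a constant $K'\geq1$, depending on $\omega$ and $(u_0,u_1)$ but not on $N$, such that
$$E(\tilde w(0))\leq E_0:=K'N^{2-2\sigma},\qquad\|z\|_{S(\R)}\leq K'N^{1/p-\sigma},$$
and $\|z\|_Z\leq K'N^{3/10-\sigma}$ if $d=4$.

If $d=4$, the condition $\sigma>\frac{11}{18}$ is equivalent to $\sigma-\frac3{10}>\frac25(2-2\sigma)$. Also $\|z\|_S\to0$ as $N\to\infty$. So Proposition \ref{four} applies for large $N$.

If $d=5$, the condition $\sigma>\frac89$ is equivalent to $\sigma-\frac37>\frac{29}{14}(2-2\sigma)$. So Proposition \ref{five} applies for large $N$.

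In both cases $\tilde w$ is global, belongs to $S(\R)$ and scatters in $\Hs$ in both directions. The same is true of $u-v^\omega=\tilde w-(v^\omega-z)$, and $u=\tilde w+z\in S(\R)$.
\end{proof}

\section{A logarithmically supercritical equation}

Here $d=4$ and $F'(u)=u^3\log^\gamma(2+u^2)$ with $0\leq\gamma\leq\frac12$. Since $F'(u)/u$ is non negative and increases with $|u|$, condition \eqref{defoc} holds. We follow the iteration of \cite{Tao2}, with Theorem \ref{th1} in place of the radial estimate used there.

Let $u$ be the smooth solution, defined on a maximal interval $[0,T^*)$. It is compactly supported in $x$. By the classical local theory, $T^*=\infty$ if $u$ is bounded. For $I\subset[0,T^*)$, set
$$\beta(I)=\|u\|_{L^4(I,L^{16/3})},\qquad A(I)=\|\nabla u\|_{L^4(I,L^{16/5})}+\|\partial u\|_{L^\infty(I,\dot H^{1/2})},$$
where $\nabla=\nabla_x$. By Theorem \ref{th1}, $\beta([0,T^*))<\infty$. Sobolev's inequality gives
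\begin{equation}\label{sobA}
\|u\|_{L^4(I,L^{16})}+\|u\|_{L^\infty(I,L^8)}\lesssim A(I).
\end{equation}

\begin{lemma}\label{step}
There are $C_0\geq1$ and $\varepsilon>0$ with the following property. Let $I=[t_0,t_1]\subset[0,T^*)$ and $\alpha\geq1$. If $\|\partial u(t_0)\|_{\dot H^{1/2}}\leq\alpha$ and $\beta(I)^4\leq\varepsilon/\log(2+\alpha)$, then $A(I)\leq2C_0\alpha$.
\end{lemma}

\begin{proof}
Let $\lambda\geq2$. Considering $|u|\leq\lambda$ and $|u|>\lambda$ separately, we find
$$|F''(u)|\lesssim(\log\lambda)^{1/2}u^2+\lambda^{-1/2}|u|^3 .$$
By H\"older's inequality and \eqref{sobA}, $\|u^3\|_{L^2L^{8/3}}\lesssim\beta A^2$. Taking $\lambda=(2+A)^4$ gives
\begin{equation}\label{pot}
\|F''(u)\|_{L^2(I,L^{8/3})}\lesssim\beta^2\log^{1/2}(2+A)+\beta .
\end{equation}
We apply \eqref{str2} to the equation $\Box\nabla u=-F''(u)\nabla u$. We get
$$A\leq C_0\alpha+C\big(\beta^2\log^{1/2}(2+A)+\beta\big)A .$$
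If $\varepsilon$ is small, the last term is at most $A/2$ as long as $A\leq4C_0\alpha$. We conclude by continuity in $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\alpha_k=(2C_0)^k\big(1+\|\partial u(0)\|_{\dot H^{1/2}}\big)$. The series $\sum_k1/\log(2+\alpha_k)$ diverges. Since $\beta([0,T^*))$ is finite, we can cut $[0,T^*)$ into finitely many consecutive intervals $I_0,I_1,\dots$ with $\beta(I_k)^4\leq\varepsilon/\log(2+\alpha_k)$. By Lemma \ref{step} and induction, $A(I_k)\leq\alpha_{k+1}$. Hence $A_*=A([0,T^*))$ is finite.

We differentiate once more. As $|F'''(u)|\lesssim|u|+u^2$,
$$|\Box\nabla^2u|\lesssim|F''(u)|\,|\nabla^2u|+(|u|+u^2)\,|\nabla u|^2 .$$
Let $A'(I)=\|\nabla^2u\|_{L^4(I,L^{16/5})}+\|\partial u\|_{L^\infty(I,\dot H^{3/2})}$. By Sobolev's inequality and interpolation, $\|\nabla u\|_{L^4L^r}\lesssim A_*+A'$ for $\frac{16}5\leq r\leq16$. By H\"older's inequality,
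\begin{align*}
\big\|u\,|\nabla u|^2\big\|_{L^{4/3}L^{16/11}}&\leq\beta\,\|\nabla u\|_{L^4L^{16/5}}\|\nabla u\|_{L^4L^{16/3}},\\
\big\|u^2|\nabla u|^2\big\|_{L^{4/3}L^{16/11}}&\leq\beta\,\|u\|_{L^\infty L^8}\|\nabla u\|_{L^4L^{16/5}}\|\nabla u\|_{L^4L^{16}} .
\end{align*}
We combine these bounds with \eqref{str2}, \eqref{sobA} and \eqref{pot}. On any $I=[t_0,t_1]$ with $\beta(I)\leq1$,
$$A'(I)\leq C\|\partial u(t_0)\|_{\dot H^{3/2}}+C(A_*)\,\beta(I)\,\big(1+A'(I)\big).$$
Finitely many intervals with $C(A_*)\beta(I)\leq\frac12$ cover $[0,T^*)$. So $A'([0,T^*))$ is finite. Thus $u$ is bounded in $\dot H^{3/2}\cap\dot H^{5/2}\subset L^\infty(\R^4)$, and $T^*=\infty$.

Since $u$ is bounded, $|F'(u)|\leq C_u|u|^3$. On a compact interval $I$, \eqref{str1} and Lemma \ref{interp} give
$$\|u\|_{W(I)}\lesssim E^{1/2}+C_u\|u\|_{B(I)}^2\|u\|_{W(I)} .$$
By Theorem \ref{th1}, we can cut $[0,\infty)$ into finitely many intervals on which the last term is absorbed. Hence $u\in W\cap S$ and $F'(u)\in L^1([0,\infty),L^2)$. So $u$ scatters as $t\to+\infty$. Negative times are treated in the same way.
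\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} H. Bahouri and P. G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. 121 (1999).

\bibitem{BOP} \'A. B\'enyi, T. Oh and O. Pocovnicu, \emph{Wiener randomization on unbounded domains and an application to almost sure well-posedness of NLS}, Excursions in Harmonic Analysis, vol. 4, Birkh\"auser, 2015.

\bibitem{Bo} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998).

\bibitem{Br} B. Bringmann, \emph{Almost sure scattering for the energy critical nonlinear wave equation}, Amer. J. Math. 143 (2021).

\bibitem{BT} N. Burq and N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I, II}, Invent. Math. 173 (2008).

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

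\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{Di} P. A. M. Dirac, \emph{Forms of relativistic dynamics}, Rev. Mod. Phys. 21 (1949).

\bibitem{DLM1} B. Dodson, J. L\"uhrmann and D. Mendelson, \emph{Almost sure scattering for the 4D energy-critical defocusing nonlinear wave equation with radial data}, Amer. J. Math. 142 (2020).

\bibitem{DLM2} B. Dodson, J. L\"uhrmann and D. Mendelson, \emph{Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger equation}, Adv. Math. 347 (2019).

\bibitem{KeT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KlT} S. Klainerman and D. Tataru, \emph{On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$}, J. Amer. Math. Soc. 12 (1999).

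\bibitem{LM} J. L\"uhrmann and D. Mendelson, \emph{Random data Cauchy theory for nonlinear wave equations of power-type on $\R^3$}, Comm. Partial Differential Equations 39 (2014).

\bibitem{Mo} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London A 306 (1968).

\bibitem{Na} K. Nakanishi, \emph{Unique global existence and asymptotic behaviour of solutions for wave equations with non-coercive critical nonlinearity}, Comm. Partial Differential Equations 24 (1999).

\bibitem{Po} O. Pocovnicu, \emph{Almost sure global well-posedness for the energy-critical defocusing nonlinear wave equation on $\R^d$, $d=4$ and $5$}, J. Eur. Math. Soc. 19 (2017).

\bibitem{Roy} T. Roy, \emph{Global existence of smooth solutions of a 3D log-log energy-supercritical wave equation}, Anal. PDE 2 (2009).

\bibitem{SS} J. Shatah and M. Struwe, \emph{Well-posedness in the energy space for semilinear wave equations with critical growth}, Int. Math. Res. Not. (1994).

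\bibitem{Sp} M. Spitz, \emph{On the almost sure scattering for the energy-critical cubic wave equation with supercritical data}, Commun. Pure Appl. Anal. 21 (2022).

\bibitem{SZ} Q. Su and Z. Zhao, \emph{Global well-posedness and scattering for the three-dimensional defocusing cubic Schr\"odinger equation in $H^s$, $s>\frac12$}, arXiv:2609.24830.

\bibitem{Su} L. Susskind, \emph{Model of self-induced strong interactions}, Phys. Rev. 165 (1968).

\bibitem{dS} A.-S. de Suzzoni, \emph{Large data low regularity scattering results for the wave equation on the Euclidian space}, arXiv preprint, 2011.

\bibitem{Tao1} T. Tao, \emph{Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions}, Dyn. Partial Differ. Equ. 3 (2006).

\bibitem{Tao2} T. Tao, \emph{Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data}, J. Hyperbolic Differ. Equ. 4 (2007).

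\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, \emph{The nonlinear Schr\"odinger equation with combined power-type nonlinearities}, Comm. Partial Differential Equations 32 (2007).

\end{thebibliography}

\end{document}
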